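\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\cp}{\mathbb{CP}}
\DeclareMathOperator{\symp}{Symp}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Hyperbolic twists of symplectic $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a smoothly trivial symplectomorphism to every Lagrangian surface of genus $G\ge2$ with $G$ cone points. It has infinite order in the symplectic mapping class group of any closed aspherical $4$-manifold with centerless fundamental group. Such surfaces exist, for suitable product forms, in every product of two surfaces of genus at least two.
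\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

For a closed symplectic $4$-manifold $(X,\omega)$, put
\[
\mathcal K(X,\omega)=\ker\bigl(\pi_0\symp(X,\omega)\to\pi_0\diff(X)\bigr).
\]
Seidel found the first non-trivial elements of this group, the squared Dehn twists along Lagrangian spheres, see \cite{Se2}. Shevchishin and Smirnov \cite{SS} added the elliptic twists along $(-1)$-tori, and showed that these can have infinite order on a blown-up ruled surface. The group is now known to be infinitely generated for some $K3$ surfaces \cite{ShSm} and blown-up tori \cite{Sm}. For rational surfaces see \cite{LLW}, and for manifolds with concave boundary see \cite{Du}.

The two twists have a common origin. Almost-complex structures that admit an embedded curve $C$ of genus $G$ form a locus of expected codimension two exactly when
\[
C^2=G-2.
\]
If a loop around this locus is tamed by cohomologous forms that give $C$ no positive area, it produces a symplectomorphism. The case $G=0$ gives the squared Dehn twist, and $G=1$ gives the elliptic twist. In these two cases $C^2<0$, so the area of $C$ can be reduced by deflation. For $G\ge2$ there is no deflation.

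In this paper we construct the twists for all $G\ge2$ and call them \emph{hyperbolic twists}. They occur in products of hyperbolic surfaces. These products have $\pi_2=0$ and an even intersection form, so they carry neither of the earlier twists.

\begin{thm}\label{main}
Let $g,h\ge2$, and let $\omega_\rho$ be the product form on $\Sigma_g\times\Sigma_h$ for which the factors have areas $\rho$ and $1$. For every sufficiently large $\rho\in\frac12\zz$ there are elements $T_1,T_2,\ldots$ of $\mathcal K(\Sigma_g\times\Sigma_h,\omega_\rho)$ that form a free basis of the abelianization of the subgroup they generate. In particular, each $T_i$ is smoothly isotopic to the identity and has infinite order in the symplectic mapping class group.
\end{thm}

For $g=h=2$ the proof works for all half-integers $\rho\ge7/2$. We know of no published example of a closed aspherical $4$-manifold with $\mathcal K\ne1$.

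Theorem~\ref{main} is an instance of a general result. A \emph{conical Lagrangian surface} is a closed connected oriented surface $L$, topologically embedded in $X$, that is smooth and Lagrangian away from finitely many points. Near each of these \emph{cone points} we require Darboux coordinates $(z,\zeta)\in\cc^2$ in which
\begin{equation}\label{cone}
L=\Bigl\{z=\frac{i\,\bar\zeta^{2}}{\sqrt2\,|\zeta|}\Bigr\},\qquad\text{oriented by }\zeta .
\end{equation}
This is the simplest of the cones of Schoen and Wolfson \cite{SW}.

\begin{thm}\label{general}
Let $(X,\omega)$ be a closed symplectic $4$-manifold, and let $G\ge2$.

{\rm(i)} Every conical Lagrangian surface $L\subset X$ of genus $G$ with exactly $G$ cone points has a hyperbolic twist $T_L\in\mathcal K(X,\omega)$, supported in any given neighbourhood of $L$.

{\rm(ii)} Suppose that $X$ is aspherical and $\pi_1(X)$ has trivial center. If such surfaces $L_1,L_2,\ldots$ lie in pairwise distinct homology classes, then in any relation among the $T_{L_i}$ the exponent sum of each $T_{L_i}$ is zero.
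\end{thm}

We use the framework of Abreu--McDuff \cite{AM,McD2}, as \cite{SS} does, together with Kronheimer's idea \cite{Kr} of counting curves over a disc that bounds a loop of forms. Two new steps are needed.

The first replaces deflation. We deform a neighbourhood of $L$, through disc bundles with positively curved connections, to a model in which the loop can be written down. This draws on Weinstein's fat bundles \cite{We} and on Giroux's treatment of horizontal contact structures by holonomy \cite{Gi}.

The second is Theorem~\ref{vanish}: the count of fiberwise curves vanishes for every bundle over $S^2$ with a fiber as in (ii). Such counts are the parametric Gromov--Witten invariants of \cite{LO,Bu}. The proof counts pseudoholomorphic sections, in the spirit of \cite{Se1}. It needs no gauge theory and no knowledge of $\pi_1\diff(X)$.

\section{Construction of the hyperbolic twist}

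\subsection{Degenerations and twists}
Let $D\subset\cc$ be the closed unit disc.

\begin{defn}
A \emph{degeneration of genus $G$} of $(X,\omega)$ is a smooth family $(\omega_v,J_v)_{v\in D}$ of $2$-forms and almost-complex structures, together with an embedded connected $J_0$-holomorphic curve $C$ of genus $G$ with $C^2=G-2$, such that:
\begin{enumerate}
\item[(D1)] $\omega_v=\omega+d\beta_v$ and $\beta_1=0$;
\item[(D2)] $\omega_v(e,J_ve)\ge0$ for each tangent vector $e\ne0$, with equality exactly when $v=0$ and $e\in TC$;
\item[(D3)] $C$ is \emph{regular in the family}, that is, the linearized Cauchy--Riemann equation at $(0,C)$, with $v$, the map and the modulus of the domain all varying, is an isomorphism.
\end{enumerate}
\end{defn}

By (D2) we have $\omega(C)=0$. By adjunction $c_1(C)=-G$, so the operator in (D3) has index $2+2(G-1)+2c_1(C)=0$.

The forms $\omega_v$ with $|v|=1$ make a loop of cohomologous symplectic forms based at $\omega$. Moser's isotopy along this loop ends at a symplectomorphism of $\omega$. Its class in $\mathcal K(X,\omega)$ is the \emph{twist} of the degeneration. To prove Theorem~\ref{general}(i) we construct a degeneration supported near $L$.

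\subsection{Fibered forms}
Let $\Sigma$ be a closed oriented surface of genus $G$. Let $N\to\Sigma$ be the unit disc bundle of a Hermitian line bundle of degree $G-2$, and put $Y=\partial N$. In a local unitary trivialization the fiber coordinate is $w=p+iq=re^{i\theta}$. We consider pairs $(\lambda,\xi)$, where $\lambda$ is a $1$-form on $N$ and $\xi$ is a connection on $Y$, locally of the form
\[
\lambda=\tfrac12r^2d\theta+H,\qquad \xi=\ker(d\theta+\eta).
\]
Here $H$ and $\eta$ are $1$-forms on the base that depend on $w$ and on $\theta$ respectively. Subscripts $p,q,\theta$ denote derivatives. Put
\begin{equation}\label{RKQ}
R=d_\Sigma H-H_p\wedge H_q,\quad K=d_\Sigma\eta-\eta\wedge\eta_\theta,\quad Q=(d_\Sigma H-\eta\wedge H_\theta)|_{r=1}.
\end{equation}
Direct calculation gives
\begin{equation}\label{square}
d\lambda=(dp-H_q)\wedge(dq+H_p)+R,
\end{equation}
as well as $(d\theta+\eta)\wedge d\eta=d\theta\wedge K$ and $d\lambda|_\xi=Q$.

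We call $\xi$ \emph{positive} if $K>0$. We call the pair \emph{admissible} if $R,K,Q>0$. This means that $d\lambda$ is symplectic, that $\xi$ is a positive contact structure, and that $d\lambda$ is positive on $\xi$.

For a complex $1$-form $u$ write $|u|^2=\frac i2u\wedge\bar u$. If $\Gamma$ is a real $1$-form and $du=in\,\Gamma\wedge u$, then
\begin{equation}\label{harm}
\eta=\Gamma+\re(e^{in\theta}u)\quad\text{has}\quad K=d\Gamma+n|u|^2.
\end{equation}

Fix a positively oriented coordinate disc $U=\{x\in\cc:|x|\le6\}$ in $\Sigma$ and a trivialization of $N$ over $U$. Up to isomorphism these data depend only on $G$. Put $\Delta=\{|x|\le2\}$. A connection is \emph{Euclidean} over a subset of $U$ if $\eta=2\re(e^{i\theta}dx)$ there. A pair is Euclidean if, in addition, $H-\re(w\,dx)$ is independent of $w$ there. By a \emph{gauge transformation} we mean a map $\Sigma\to S^1$ equal to $1$ on $U$.

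\subsection{Two connectedness lemmas}

\begin{lem}\label{hol}
Let $\xi_0,\xi_1$ be positive connections that are Euclidean over $U$. After a gauge transformation of $\xi_1$, they are joined by a path of positive connections that are Euclidean over $\Delta$.
\end{lem}

\begin{proof}
We measure holonomy in full turns. Holonomy maps then lift to the group $\mathcal G$ of diffeomorphisms of $\rr$ that commute with integer translations. This group is a convex set of functions.

\emph{Step 1: squares} (compare \cite[\S1]{Gi}). Over a square with coordinates $(s,t)\in[0,1]^2$, trivialize the bundle by parallel transport up the left side and then along horizontal lines. The connection becomes $\ker(d\theta+f\,dt)$, with $f=0$ for $s=0$, and $K=\partial_sf\,ds\wedge dt$. So the clockwise boundary holonomy of a positive connection is $>\id$.

Conversely, take a path of connections over the square that are positive near the boundary and have boundary holonomy $>\id$. Suppose its two endpoints are positive. We claim that the path can be made positive, relative to its endpoints and to a neighbourhood of the boundary.

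Indeed, transport down the right side is a path in $\mathcal G$ from $\id$ to the holonomy, with positive velocity near its ends. There is another such path, equal to it near the ends, with positive velocity throughout. Passing from one to the other is a change of trivialization near the right side, independent of $s$ there, which we cut off in the interior. After this change $f>0$ for $s=1$. The germ of $f$ along the boundary then extends over the square with $\partial_sf>0$. Both choices range over convex sets, so they can be made with a parameter. This proves the claim.

\emph{Step 2: one inequality.} Let $\Delta'=\{|x-4|\le1\}$. Along $x=4+e^{i\varphi}$, the angle $\psi=\theta+\varphi$ of a Euclidean horizontal lift satisfies $d\psi/d\varphi=1+2\sin\psi$. Start with $\psi=-\pi/2$ and travel clockwise. Then $\psi$ increases while $\varphi$ drops by $2\pi$. So the holonomy of $\partial\Delta'$ moves some point forward by more than a full turn.

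Choose a standard system of $2G$ loops based at $x=2$ that cuts $\Sigma\setminus\Delta$ into a polygon $E$. Arrange that $E$ contains $\Delta'$, and that the segment $[2,3]$ joins $\Delta'$ to the initial corner of $E$. The clockwise holonomy of $\partial E$ is
\[
\Theta=c\circ[a_G,b_G]\circ\cdots\circ[a_1,b_1].
\]
Here $a_i,b_i\in\mathcal G$ are the holonomies of the loops in a fixed trivialization over them. The element $c$ is a lift of the holonomy of $\partial\Delta$, and it is the same for all connections that are Euclidean over $\Delta$.

The complement of $\Delta'\cup[2,3]$ in $E$ is a limit of squares. By Step 1, a positive connection has $\Theta$ at least as large as the holonomy of $\partial\Delta'$ transported along $[2,3]$. Hence there is one point $\theta_0$ such that
\begin{equation}\label{one}
\Theta(\theta_0)>\theta_0+1
\end{equation}
for both $\xi_0$ and $\xi_1$. Note that \eqref{one} implies $\Theta>\id$, because $\Theta$ is increasing and commutes with integer translations.

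\emph{Step 3: the tuples that satisfy \eqref{one} form a path-connected set, up to adding integers to the $a_i,b_i$.} The commutator $[a,b]=aba^{-1}b^{-1}$ moves a point $\theta$ by $ab(\theta')-ba(\theta')$, where $\theta'=(ba)^{-1}(\theta)$. Conjugate $(a,b)$ by the translation that takes $\theta'$ to $0$. Do this for $i=1,\ldots,G$, with $\theta$ the image of $\theta_0$ under the preceding commutators. The result is a homeomorphism of $\mathcal G^{2G}$ that commutes with adding integers. It turns \eqref{one} into
\begin{equation}\label{lin}
\sum_i\bigl(a_ib_i(0)-b_ia_i(0)\bigr)>\mathrm{const}.
\end{equation}
After a small perturbation and the addition of integers, we may assume that $a_i(0),b_i(0)\in(0,1)$. For each pair consider the four numbers
\[
a(0),\quad b(0),\quad ab(0)-a(0),\quad ba(0)-b(0).
\]
They define an open map onto the cube $(0,1)^{4G}$ with convex fibers. In these numbers \eqref{lin} is a linear inequality. The assertion follows.

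\emph{Step 4.} Gauge transformations add arbitrary integers to the $a_i,b_i$. We may therefore join the tuples of $\xi_0$ and $\xi_1$ by a path on which \eqref{one} holds. Since $\mathcal G$ is convex, this path is realized by a path of connections from $\xi_0$ to $\xi_1$ that are Euclidean near $\Delta$.

Changing the derivative of $\eta$ across the loops keeps the holonomies fixed and changes $K$ along the loops at will. So we may assume that the connections are positive near $\Delta$ and near the loops. Now apply Step 1 to a square slightly smaller than $E$.
\end{proof}

\begin{lem}\label{pairs}
Any two admissible pairs that are Euclidean over $U$ are joined, after a gauge transformation, by a path of admissible pairs.
\end{lem}

\begin{proof}
Choose $\chi\ge0$ supported in $\Delta$ with $\int(2\chi-|\nabla\chi|)\,|dx|^2>0$. A smoothed characteristic function of the disc of radius $3/2$ will do. Choose a $1$-form $\gamma$ on $\Sigma$ such that
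\[
\varrho=(2\chi-|\nabla\chi|)\,|dx|^2+d\gamma>0
\]
everywhere, and put $\mu=\chi\re(w\,dx)+\gamma$. Let $(\lambda,\xi)$ be any pair that is Euclidean over $\Delta$. By \eqref{RKQ}, replacing $\lambda$ by $\lambda+t\mu$ with $t\ge0$ increases both $R$ and $Q$ by at least $t\varrho$.

Start from the first pair and add $t\mu$, with $t$ running up to a large value. Then interpolate linearly between the two forms while the connection follows the path of Lemma~\ref{hol}. Finally let $t$ return to $0$.
\end{proof}

\subsection{The model}
This is where the degree $G-2$ is used. It is the degree of a square root of the cotangent bundle in genus $G-1$, which leaves one handle of $\Sigma$ free to carry the parameter $v$.

\begin{lem}\label{model}
There is a smooth family of pairs $(\lambda_v,\xi_v)_{v\in D}$ with $K,Q>0$, for which $H$ is a real quadratic form in $(v,w)$ and $R$ is a positive definite quadratic form in $(v,w)$. The pair $(\lambda_1,\xi_1)$ is joined by admissible pairs to one that is Euclidean over $U$.
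\end{lem}

\begin{proof}
Let $\Sigma'$ be a surface of genus $G-1$ with Gauss curvature $k>-1$, and let $N'$ be a square root of its complex cotangent bundle. Locally the squaring map is $w\mapsto w^2s$, where $s$ is a unit $(1,0)$-form. The Levi-Civita connection gives a form $\Gamma$ with $ds=2i\,\Gamma\wedge s$ and $d\Gamma=\frac k2|s|^2$. By \eqref{harm}, the connection given by $\Gamma+\re(e^{2i\theta}s)$ is positive. Let $T$ be the flat torus $\cc/13\,\zz[i]$.

Write $\Sigma=\Sigma^-\sqcup Z\sqcup\Sigma^+$, where $Z$ is a closed annulus and $\Sigma^+$ is a punctured torus. Choose smooth maps $\kappa_-\colon\Sigma\to\Sigma'$ and $\kappa_+\colon\Sigma\to T$ as follows: $\kappa_\pm$ is an orientation-preserving diffeomorphism of $\Sigma^\pm$ onto the complement of a point, and sends the rest of $\Sigma$ to that point.

Take $N=\kappa_-^*N'$, which is trivialized over $Z\cup\Sigma^+$. The pulled-back connection form $\eta'$ has curvature $K'>0$ over $\Sigma^-$ and vanishes over $Z\cup\Sigma^+$. The closed complex form $u=d\kappa_+$ has $|u|^2>0$ on $\Sigma^+$ and vanishes elsewhere. Take $U\subset\Sigma^+$ with $u=dx$.

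Choose $1$-forms $\alpha,\gamma$ on $\Sigma$ such that $d\alpha>0$ on $Z\cup\Sigma^+$ and $\sigma=|u|^2+d\gamma>0$ on $\Sigma$. For small $\delta>0$ put
\begin{align*}
H&=\tfrac12r^2(\eta'+\delta\alpha)+\re(vw\,u)+|v|^2\gamma,\\
\eta&=\eta'+\delta\alpha+2\re(ve^{i\theta}u).
\end{align*}
Then $H$ is quadratic in $(v,w)$. Over $\Sigma^-\cup Z$ we find
\[
K=K'+\delta(d\alpha-\alpha\wedge\eta'_\theta),\qquad R=\tfrac12r^2K+|v|^2\sigma,\qquad Q=R|_{r=1}.
\]
The coefficient of $\delta$ in $K$ is positive wherever $K'=0$. Hence $K>0$ for small $\delta$, and $R$ and $Q$ are as required.

Over $Z\cup\Sigma^+$ we find
\begin{gather*}
R=\tfrac12\delta r^2d\alpha+\delta\,\alpha\wedge\im(vw\,u)+|v|^2\sigma,\qquad Q=R|_{r=1}+|v|^2|u|^2,\\
K=\delta\bigl(d\alpha+2\alpha\wedge\im(ve^{i\theta}u)\bigr)+4|v|^2|u|^2.
\end{gather*}
Here $R$ is positive definite for small $\delta$, and so $Q>0$. Near $Z$ the form $u$ is small, so the bracket in $K$ is positive. Away from $Z$ we have $K\ge c\delta-c'\delta|v|+c|v|^2$, with positive constants independent of $\delta$. This is positive for small $\delta$.

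For $v=1$ and $\delta=0$ we have $R,Q>0$ everywhere and $K>0$ near $U$. So for small $\delta$ the pair $(\lambda_1,\xi_1)$ stays admissible while $\alpha$ is cut off near $U$. The result is Euclidean over $U$.
\end{proof}

\begin{prop}\label{local}
Suppose that $(\lambda,\ker\lambda|_Y)$ is admissible and Euclidean over $U$. Then $(\operatorname{int}N,d\lambda)$ has a degeneration of genus $G$, with $C$ homologous to the zero section, such that $\beta_v=0$ and $J_v$ is independent of $v$ outside a compact set.
\end{prop}

\begin{proof}
Fix a complex structure on $\Sigma$. For the family of Lemma~\ref{model}, define $J_v$ by requiring that $N\to\Sigma$ be holomorphic and that $dw+iH_p-H_q$ have type $(1,0)$. By \eqref{square}, the pairs $(d\lambda_v,J_v)$ satisfy (D2), with $C$ the zero section.

We check (D3). Since the projection is holomorphic and $G\ge2$, an element of the kernel is a vertical deformation with fixed domain. The equation for holomorphic sections is
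\[
(dw+iH_p-H_q)^{0,1}=0.
\]
It is real-linear in $(v,w)$, because $H$ is quadratic. So a small element of the kernel is an actual $J_v$-holomorphic section. Its area is zero by Stokes' theorem, and (D2) gives $v=0$ and $w=0$. The index is zero, so (D3) holds.

It remains to make the family standard at infinity. By Lemmas~\ref{pairs} and \ref{model}, after a gauge transformation the family extends to a family $(\lambda_y,\xi_y)$ over $D\cup I$. Here $I$ is an interval of admissible pairs attached at $1\in D$, and its free end $y_0$ is the given pair.

Put $\alpha_y=\frac12(d\theta+\eta_y)$ and $\lambda'_y=\lambda_y|_Y$. Following Eliashberg \cite{El}, attach $[0,\infty)\times Y$ to $N$ with the $1$-form $\chi(t)\lambda'_y+t\alpha_y$. The cut-off satisfies $\chi=1$ for $t\le t_0$, $\chi=0$ for $t\ge2t_0$, and $|\chi'|\le2/t_0$. The differential of this form is symplectic when
\[
(\alpha_y+\chi'\lambda'_y)\wedge(\chi\,d\lambda'_y+t\,d\alpha_y)>0.
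\]
For $t\le t_0$ this follows from $K,Q>0$. For $t\ge t_0$ the term $t\,\alpha_y\wedge d\alpha_y$ dominates, provided $t_0$ is large. The primitives agree on $Y$. So the neighbourhood theorem for hypersurfaces, with parameters, glues the pieces into a family of exact forms $d\hat\lambda_y$ on one open manifold $\hat N$.

At infinity $\hat\lambda_y=t\alpha_y$. Apply Gray's theorem over the contractible space $D\cup I$, lift the isotopies to the symplectization, and cut them off. After this change by diffeomorphisms, $\hat\lambda_y=\hat\lambda_{y_0}$ outside a compact set. Moser's theorem along $I$ lets us assume that $d\hat\lambda_1=d\hat\lambda_{y_0}$. Keep $J_v$ near $C$, and extend it by tame structures that are independent of $v$ at infinity. With $\beta_v=\hat\lambda_v-\hat\lambda_1$ we get a compactly supported degeneration of $(\hat N,d\hat\lambda_{y_0})$.

At $y_0$ we have $\lambda'_{y_0}=\alpha_{y_0}$. So $(\hat N,\hat\lambda_{y_0})$ is the completion of the Liouville domain $(N,\lambda)$. Push the degeneration into $\operatorname{int}N$ by the negative Liouville flow and rescale it.
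\end{proof}

\subsection{The twist along a conical Lagrangian surface}

\begin{prop}\label{embed}
Let $L\subset X$ be a conical Lagrangian surface of genus $G\ge2$ with $G$ cone points. Every neighbourhood of $L$ supports a degeneration of genus $G$ with $[C]=[L]$.
\end{prop}

\begin{proof}
Near a cone point substitute $\zeta=\sqrt2\,|x|x$. Then \eqref{cone} becomes $z=i\bar x^2$, and $|d\zeta|^2$ becomes $|d(x^2)|^2$. Let $\Sigma$ be the surface $L$, with $x$ as a smooth coordinate near each cone point.

Choose a metric on $\Sigma$ that is induced by the map $x\mapsto x^2$ near these points, is smooth elsewhere, and is flat on some other disc. Extend the complex cotangent bundle across the cone points by the unit frame $d(x^2)$. The resulting Hermitian line bundle has degree $2G-2-G=G-2$.

In a local unit frame $u$, the Levi-Civita connection gives a form $\Gamma$ with $du=i\,\Gamma\wedge u$ and $d\Gamma=k|u|^2$, where $k$ is the Gauss curvature. Put
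\[
\lambda^0=\tfrac12r^2(d\theta+\Gamma)+\re(wu),\qquad\text{so that}\qquad R=(1+\tfrac12kr^2)|u|^2 .
\]
Near a cone point we have $\Gamma=0$. There \eqref{square} reads $d\lambda^0=|dz|^2+|u|^2$, with $z=w+i\bar x^2$. Thus $(w,x)\mapsto(z,\zeta)$ is a homeomorphism that is symplectic for $x\ne0$ and takes the zero section to $L$.

Away from the cone points the zero section is Lagrangian. Weinstein's neighbourhood theorem, relative to smaller charts, extends these maps to a topological embedding of $\{r\le\epsilon\}$ in $X$. It is symplectic off the fibers over the cone points.

Let $\gamma$ be a $1$-form supported in these charts, rotation invariant in each, with $d\gamma>0$ at the cone points. For small $\delta>0$, the form $|u|^2+\delta\,d\gamma$ is the pull-back of $|d\zeta|^2$ by a radial diffeomorphism $x\mapsto\zeta$. This diffeomorphism agrees with the old substitution near the boundary of the chart. Using it instead, we obtain a smooth symplectic embedding of $\{r\le\epsilon\}$ with the form $d(\lambda^0+\delta\gamma)$.

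Rescale the fibers to radius $1$ and divide the form by $\epsilon^2$. We get a form $\lambda$ of the same kind, with lengths on $\Sigma$ divided by $\epsilon$ and with $\delta'=\delta/\epsilon^2$ in place of $\delta$. For small $\epsilon$ we have $|k|<1$, and the flat disc contains a copy of $U$. The connection $\ker\lambda|_Y$ has $\eta=\Gamma+2\re(e^{i\theta}u)+2\delta'\gamma$. Hence
\[
2Q=K=(k+4)|u|^2+2\delta'(d\gamma-\gamma\wedge\eta_\theta).
\]
At the cone points $\eta_\theta=0$ and $d\gamma>0$, so $K>0$ for small $\delta'$. Proposition~\ref{local} now applies.
\end{proof}

We define $T_L$ to be the twist of any such degeneration. This proves Theorem~\ref{general}(i). Nothing below depends on the choices made.

\section{Bundles over the sphere}

\subsection{A vanishing theorem}
In this section $X$ is closed and aspherical, and $\pi_1(X)$ has trivial center. Let $\pi\colon P\to S^2$ be a smooth bundle with fiber $X$. The image of $\pi_2(S^2)\to\pi_1(X)$ is central, so $\pi_1(P)=\pi_1(X)$. The classifying map $P\to X$ and the projection $\pi$ therefore give a homotopy equivalence $P\to X\times S^2$. We use it to regard the homology and cohomology of $X$ as summands of those of $P$.

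A holomorphic cycle is a sum of irreducible holomorphic curves with positive integer coefficients. A curve in a fiber that is regular in the family has a sign, given by the usual orientation of determinant lines. This sign changes with the orientation of the base.

\begin{thm}\label{vanish}
Let $J$ be a fiberwise almost-complex structure on $P$, tamed on each fiber by a closed $2$-form $\Omega$ on $P$. Let $A\in H_2(X;\zz)$ satisfy $c_1(A)=-G$ with $G\ge2$. Suppose that the only holomorphic cycles of class $A$ in the fibers are finitely many embedded connected curves of genus $G$, each regular in the family. Then the signs of these curves add up to zero.
\end{thm}

The idea is to deform the condition that a curve lie in one fiber. At the end of the deformation, all of the curve except a few small discs has to lie in one fixed fiber. Concentrating maps to a sphere near finitely many points is the device of \cite{McD1}.

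\subsection{Shearing}
We use the setting of Ruan and Tian \cite[\S2]{RT}. Level structures give a finite cover $\mathcal B$ of the Deligne--Mumford space $\overline{\mathcal M}_G$ that carries a projective family of stable curves. Embed its total space in $\cp^M$, and write $\Sigma_b\subset\cp^M$ for the curve over $b\in\mathcal B$. Over the smooth curves, $\mathcal B$ is the fine moduli space of curves with level structure.

\begin{lem}\label{finite}
There are a smooth map $\Psi\colon\cp^M\to\rr^2$ and a number $m$ such that $\Psi$ is at most $m$-to-one on every $\Sigma_b$.
\end{lem}

\begin{proof}
Realize $\cp^M$ as a real algebraic subset of a Euclidean space. Let $Z_t$, $t\in S$, be a semialgebraic family of sets of dimension at most $d$, where $d\ge1$. Call a polynomial \emph{bad} for $t$ if one of its level sets meets $Z_t$ in dimension $d$.

A bad polynomial is constant on one of the finitely many $d$-dimensional irreducible components of the Zariski closure of $Z_t$. Each such component is infinite. So among polynomials of degree at most $n$, those that are bad for $t$ lie in finitely many subspaces of codimension at least $n$. If $n>\dim S$, some polynomial is bad for no $t$.

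Apply this to the family $\Sigma_b$ to get $\Psi_1$. Apply it to the level sets of $\Psi_1$ on the $\Sigma_b$ to get $\Psi_2$. Then $\Psi=(\Psi_1,\Psi_2)$ has finite fibers on each $\Sigma_b$. Finite sets in a semialgebraic family have bounded cardinality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vanish}]
Choose a point $\infty\in S^2$ whose fiber $X_\infty$ has no holomorphic cycle of class $A$. Let $\kappa\colon\rr^2\to S^2$ be a smooth map that sends the open unit disc onto $S^2\setminus\infty$ by an orientation-preserving diffeomorphism, and the rest to $\infty$. For $y\in\rr^2$ and $\tau\ge0$ put
\[
\varphi_{y,\tau}=\kappa(y+\tau\Psi)\colon\cp^M\to S^2.
\]
Split $TP$ into the tangent spaces of the fibers and their $\Omega$-orthogonal complements. Write $\nabla f$ for the vertical part of $df$. Consider the triples $(y,b,f)$ with
\begin{equation}\label{eq}
f\colon\Sigma_b\to P,\qquad \pi\circ f=\varphi_{y,\tau}|_{\Sigma_b},\qquad f_*[\Sigma_b]=A,\qquad (\nabla f)^{0,1}=0.
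\end{equation}
After $\kappa^*P$ is trivialized, this is an inhomogeneous Cauchy--Riemann equation for maps to $X$, with $J$ depending on the point of the domain. Its index is $0$ for fixed $\tau$.

\emph{Step 1: $\tau=0$.} Here $f$ is a holomorphic map into a fiber. One component of $\Sigma_b$ has degree one onto one of the given curves, so it has geometric genus $G$. By stability it is all of $\Sigma_b$, and $f$ is an isomorphism onto that curve. Thus the solutions are regular, and each given curve appears with its sign once for every level structure.

\emph{Step 2: there are no solutions for large $\tau$.} On horizontal planes, $\Omega$ is a bounded function times $\pi^*\mathrm{vol}$. For $\tau>0$ the map $\varphi_{y,\tau}|_{\Sigma_b}$ is at most $m$-to-one over $S^2\setminus\infty$. So the vertical energy of a solution satisfies
\begin{equation}\label{energy}
\int_{\Sigma_b}(\nabla f)^*\Omega\ \le\ \Omega(A)+\mathrm{const}\int_{\Sigma_b}|\varphi_{y,\tau}^*\mathrm{vol}|\ \le\ \Omega(A)+\mathrm{const}\cdot m,
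\end{equation}
uniformly in $y$, $b$ and $\tau$.

Suppose that $(y_i,b_i,f_i)$ are solutions with $\tau_i\to\infty$, and put $c_i=-y_i/\tau_i$. Outside the set $\{|\Psi-c_i|<1/\tau_i\}$, the map $f_i$ is a holomorphic map to $X_\infty$. This set meets $\Sigma_{b_i}$, by the choice of $\infty$. So the $c_i$ are bounded, and we may assume that $c_i\to c$ and $b_i\to b$.

Let $Z\subset\Sigma_b$ be the finite set consisting of the nodes and the points where $\Psi=c$. No spheres can bubble off, since $\pi_2(X)=0$. By \eqref{energy}, a subsequence of the $f_i$ therefore converges on compact subsets of $\Sigma_b\setminus Z$ to a holomorphic map into $X_\infty$ of finite energy. By removal of singularities \cite[Ch.~4]{MS}, the limit extends to a holomorphic map $f$ on the normalization of $\Sigma_b$.

Cut the domains along small circles around the punctures. Outside these circles, $f_i$ is uniformly close to $f$ for large $i$. The remaining pieces of $\Sigma_{b_i}$ are discs and annuli, and the discs of $f$ cap them off to spheres. Spheres are null-homologous in $X$. Hence $f$ represents $A$, contrary to the choice of $\infty$.

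\emph{Step 3: cobordism.} Fix $\tau_0$ for which \eqref{eq} has no solutions, and let $\tau$ range over $[0,\tau_0]$. For $|y|>1+\tau_0\max|\Psi|$ we have $\varphi_{y,\tau}\equiv\infty$, so again there are no solutions.

Replace the last equation in \eqref{eq} by $(\nabla f)^{0,1}=\nu_{y,\tau}$. Here $\nu$ is a generic inhomogeneous term in the sense of \cite{RT}, compactly supported in $(y,\tau)\in\rr^2\times(0,\tau_0)$. As there are no sphere bubbles, Gromov compactness shows that the space of all solutions $(\tau,y,b,f)$ is compact.

The curves $\Sigma_b$ are embedded in $\cp^M$, so $\nu$ can be varied freely on any open piece of any component. Transversality therefore holds over every stratum of $\mathcal B$, as in \cite[Proposition~2.3]{RT}. Solutions whose domain has $j\ge1$ nodes have dimension at most $1-2j$, so there are none.

We obtain a compact oriented $1$-manifold whose boundary is the set of solutions in Step 1. The signed count of that set is zero.
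\end{proof}

\subsection{Independence of the twists}

\begin{proof}[Proof of Theorem~\ref{general}(ii)]
Take the degenerations that define the $T_{L_i}$. By reparametrizing them and changing $J_v$ near $v=1$, we may assume that near $v=1$ they are all equal to one constant pair $(\omega,J)$.

A word in the twists comes from a concatenation of their loops. This loop bounds a family $(\omega_y,J_y)$ over a disc $D_+$, namely the boundary connected sum of copies of the degenerations. A copy has its orientation reversed if the corresponding exponent is $-1$.

Suppose that the word is trivial in $\pi_0\symp(X,\omega)$. Then Moser's isotopy can be closed up by a symplectic isotopy. So there is a loop of diffeomorphisms $g_y$, $y\in\partial D_+$, with $\omega_y=g_y^*\omega$. Use it to glue $D_+\times X$ to a second product $D_-\times X$ that carries the constant form $\omega$. Extend $J_y$ over $D_-$ by $\omega$-tame structures.

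We obtain a bundle $P\to S^2$ with fiberwise closed forms $\omega_y$ of class $[\omega]$. They tame $J_y$ except on the tangent planes of finitely many curves, one for each letter of the word.

These curves are disjoint and have $c_1=-G$. So minus the vertical first Chern class has a closed representative $\sigma$ that is a positive area form on each of them. By (D2) and compactness of the vertical unit sphere bundle, $\omega_y+t\sigma$ tames $J_y$ for all $y$ when $t>0$ is small. These forms represent the restrictions of one class on $P$. They thus differ from the restrictions of a closed form by fiberwise exact forms. Extending fiberwise primitives to a $1$-form on $P$, we get a closed form $\Omega$ that tames $J$ on every fiber.

Let $A=[L_i]$. A holomorphic cycle of class $A$ has zero $\omega_y$-area. By (D2) it is a multiple of one of our curves, and the multiple is $1$ because $c_1(A)=-G$. The classes $[L_j]$ are distinct, so the cycles of class $A$ correspond exactly to the letters $T_{L_i}^{\pm1}$. They are regular by (D3). Their signs add up to plus or minus the exponent sum of $T_{L_i}$. By Theorem~\ref{vanish} this sum is zero.
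\end{proof}

\section{Products of surfaces}

\subsection{Building blocks}
Let $F=\Sigma_h$ have area $1$. For a surface $S$ with an area form, $\bar S$ denotes $S$ with the opposite form. Graphs of area-preserving maps are Lagrangian in $\bar S\times F$, and we orient them by projection to $F$. We use two operations.

\emph{Quotients.} Let $\iota\ne\id$ be an area-preserving involution of $F$. Near a fixed point it is $\zeta\mapsto-\zeta$ in a Darboux coordinate. The functions $\zeta^2/(\sqrt2|\zeta|)$ serve as Darboux coordinates on $F/\iota$, which becomes a surface of area $1/2$. The graph of the quotient map is a conical Lagrangian surface in $\overline{F/\iota}\times F$. It has one cone point for each fixed point of $\iota$.

\emph{Surgery.} Polterovich's surgery \cite{Po} replaces a transverse double point of a Lagrangian surface by a small neck. It respects the orientations of the two sheets when their intersection number is $+1$. The local model is the smoothing $\{z_1z_2=\epsilon\}$ of the coordinate axes, which is Lagrangian for $\re(dz_1\wedge dz_2)$. In $\bar F\times F$, the diagonal meets the graph of a map with intersection number equal to minus the fixed point index. So saddles give positive intersections.

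\begin{lem}\label{seed}
There are a genus two surface $S$ of area $1/2$ or $1$, a conical Lagrangian surface $L_S\subset\bar S\times F$, and an embedded circle $a\subset S$ with the following properties.

{\rm(i)} Over a collar of $a$, the surface $L_S$ consists of the graphs of two area-preserving embeddings $f_1,f_2$. The circles $a_j=f_j(a)$ are disjoint, and $F\setminus(a_1\cup a_2)$ is connected.

{\rm(ii)} Some loop in $L_S$ projects to a loop in $S$ whose intersection number with $a$ is $1$.
\end{lem}

\begin{proof}
Let $h\ge3$. Present $F$ as a double cover of a genus two surface $S$ with $2h-6$ branch points, trivial over a one-holed torus. Take the area form of $F$ to be invariant. Let $L_S$ be the graph of the covering map, and let $a$ be a non-separating circle in that one-holed torus.

Let $h=2$. Start with the double cover of the cylinder $S^1\times[-1,1]$ branched at two points. It is a four-holed sphere, and its height function has two saddles and no other critical points. Glue the two upper boundary circles to a single circle $c_+$, and the two lower ones to a circle $c_-$. This gives $F$. Choose the gluing so that the two lifts of a vertical segment close up to a circle $a$, which crosses each of $c_\pm$ once.

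On the cut surface take a Hamiltonian that is an increasing function of the height. Choose its derivative positive, and very small except near the boundary. Near the boundary arrange that the time-one map rotates the level circles by angles that increase linearly to $\pi$. This map descends to an area-preserving diffeomorphism $\phi$ of $F$, which is a Dehn twist near each of $c_\pm$.

The only fixed points of $\phi$ are the two saddles. Moreover $\phi(a)\cap a=\emptyset$. Indeed, near $c_\pm$ each level circle meets $a$ once and is rotated by an angle in $(0,\pi]$, and elsewhere the flow is short and transverse to $a$. The classes $[a]$ and $[\phi(a)]=[a]\pm[c_+]\pm[c_-]$ are linearly independent, so the complement of the two circles is connected.

Take $S=F$, $f_1=\id$ and $f_2=\phi$. Let $L_S$ be the union of the graphs of $\id$ and $\phi$, with surgery at the two saddles.
\end{proof}

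\begin{lem}\label{inv}
There is an area-preserving involution $\iota$ of $F$ with $2h-2$ fixed points such that $\iota\circ f_1=f_2$ near $a$.
\end{lem}

\begin{proof}
Present $F$ as a double cover of a torus with $2h-2$ branch points, trivial over a non-separating circle. The two lifts of that circle have connected complement. By the classification of surfaces, we may conjugate the deck involution to an involution $\iota_0$ with $\iota_0\circ f_1=f_2$ near $a$.

The average of the area form under $\iota_0$ has total area $1$ and equals the area form near $a_1\cup a_2$. The complement of these circles is connected. By Moser's theorem the two forms differ by a diffeomorphism supported in that complement. Conjugate $\iota_0$ by it.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $B_0\to S$ be the cyclic cover of degree $g-1$ defined by intersection with $a$. It has genus $g$, its area lies in $\frac12\zz$, and $a$ lifts to it. Fix one lift and again call it $a$. The preimage of $L_S$ in $\bar B_0\times F$ is a conical Lagrangian surface. It is connected by Lemma~\ref{seed}(ii).

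Take $\iota$ from Lemma~\ref{inv}, and cut the torus $F/\iota$ along the image of $a_1$. We get an annulus of area $1/2$. Over it lies the graph of the quotient map, which is a copy of $F$ cut along $a_1\cup a_2$. Near both ends of the annulus this graph consists of the graphs of $f_1$ and $f_2$.

Cut $B_0$ along $a$ and insert $n$ copies of this annulus. The result is a surface $B$ of genus $g$ and area
\[
\rho=\operatorname{area}(B_0)+n/2 .
\]
The Lagrangian pieces fit together to a conical Lagrangian surface in $\bar B\times F$. Each annulus adds $2h-2$ cone points, but raises the genus by only $h-1$. So for all large $n$ the number $G$ of cone points is at least the genus. For $g=h=2$ there are $2n$ cone points and the genus is $5+n$, so $n\ge5$ is enough.

Next we raise the genus to $G$. Choose a circle $b\subset F$ that crosses $a_1$ once and misses $a_2$. If $a'\subset B$ is a nearby parallel copy of $a$, then $a'\times b$ is a Lagrangian torus that meets our surface transversally in one point. Orient it so that the intersection is positive. Surgery raises the genus by one and keeps the cone points. Disjoint copies $a'$ give disjoint tori, so we can repeat this as often as needed.

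We obtain a conical Lagrangian surface $L$ of genus $G$ with $G$ cone points. By Moser's theorem for surfaces, $\bar B\times F$ is symplectomorphic to $(\Sigma_g\times\Sigma_h,\omega_\rho)$.

Write
\[
[L]=k\,[F]-2\,[\bar B]+A',\qquad A'\in H_1(B)\otimes H_1(F).
\]
Since $\omega_\rho(L)=0$, we have $k=2\rho>0$. Proposition~\ref{embed} gives $[L]^2=G-2\ge0$, and therefore $A'\ne0$. Some area-preserving Dehn twist $t$ of $F$ moves $A'$. It acts unipotently on homology, so the surfaces $L_i=(\id\times t^i)(L)$ lie in pairwise distinct classes.

The manifold $\Sigma_g\times\Sigma_h$ is aspherical, and its fundamental group has trivial center. By Theorem~\ref{general}, the twists $T_i=T_{L_i}$ have the required properties. \qed

\begin{rem}
Some imbalance of the areas is necessary for this construction. Suppose that $L$ is as in Theorem~\ref{general}, with degree $-l<0$ over $\Sigma_g$. Its degree over $\Sigma_h$ is then $l\rho$, and $G=-c_1(L)=l\rho(2h-2)-l(2g-2)$. Kneser's inequality $2G-2\ge l\rho(2h-2)$ gives $\rho>2(g-1)/(h-1)$. The case of positive degree is symmetric. In particular the monotone form, with $\rho=(g-1)/(h-1)$, admits no such $L$. We do not know whether $\mathcal K$ is trivial for that form.
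\end{rem}

\end{document}
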